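# The Gelfand–Kirillov dimension of birationally commutative algebras in every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $k$ be an algebraically closed field of any characteristic. Let $K/k$ be finitely generated of transcendence degree $d\ge1$, let $\sigma\in\operatorname{Aut}_kK$, and put $Q=K[t^{\pm1};\sigma]$. A locally finite $\mathbb N$-graded subalgebra $A=\bigoplus V_nt^n\subset Q$ is *big* if $V_nu^{-1}$ generates the field $K$ for some $n\ge1$ and $0\ne u\in V_n$.

A *model* is a normal projective variety with function field $K$. On each model, $\sigma$ induces a birational map $f$. We call $\sigma$ *geometric* if $f$ is an automorphism of some model.

Fix an ample class $L$ on a model and put $L_i=\sigma^iL=(f^i)^*L$. Intersections are computed on a model resolving all the maps involved. Define
$$\lambda=\lim_{n\to\infty}(L_n\cdot L^{d-1})^{1/n},\qquad \delta(n)=\max_{|i|\le n}L_i\cdot L^{d-1},$$
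$$v(n)=(L_0+\dots+L_{n-1})^d,\qquad p=\limsup_{n\to\infty}\frac{\log v(n)}{\log n}.$$
Thus $\lambda$ is the first dynamical degree (the limit exists by [Da]), and $v(n)$ is the volume of the iterated graph. The symbols $\lesssim$ and $\asymp$ denote bounds up to positive constants independent of $n$ and of the time indices.

### Previous results

* **Surfaces.** For $d=2$, Rogalski [Ro] proved that all big subalgebras have the same GK-dimension, which is $3$, $4$, $5$ or $\infty$. When it is finite, it equals $4$ exactly when $\sigma$ is not geometric. Smith [Sm] showed that $Q$ contains a free algebra exactly when $\lambda>1$. Finiteness of $\operatorname{GKdim}Q$ was treated in [BRS].
* **Independence of $A$.** Rogalski and Zhang [RZ, Question 1.5] asked the following: if one big subalgebra has finite GK-dimension, do all have the same GK-dimension, and is $\operatorname{GKdim}Q$ finite? They proved both statements for geometric $\sigma$.
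* **Geometric $\sigma$ with $\lambda=1$.** The common value is $p+1$ [Ke, RZ, LOZ]. Hu and Jiang proved $p\le d^2$ [HJ1]. They also proved $p\ge d+\kappa(\kappa+2)/4$ when $\delta(n)\asymp n^\kappa$ [HJ2]. Their *Second Gap Principle*, $p\notin((d-1)^2+1,d^2)$, is conjectured in [HJ2] and proved there for $d\le7$.
* **Arbitrary $\sigma$ with $\lambda=1$.** Hu [Hu] recently proved $\delta(n)\lesssim n^{2d-2}$ and $v(n)\lesssim n^{(d^3+2d)/3}$.
* **Slow degree growth.** The best general lower bound I know for unbounded degree sequences is that of Cantat and Xie [CX], which is of inverse Ackermann type. Urech [Ur] obtained $n^{1/d}$ for polynomial endomorphisms of $\mathbb A^d$.

### New results

**Theorem A.** *Let $A\subset Q$ be big. If $\lambda>1$, then $A$ contains a free algebra on two homogeneous generators. If $\lambda=1$, the following hold.*

1. *$\operatorname{GKdim}A=p+1$. If $A$ is finitely generated, then $\dim A_n\asymp v(n)$ over all $n\geq 1$ with $A_n\ne0$.*
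2. *If $\delta$ is bounded, then $\operatorname{GKdim}A=d+1$. Otherwise $d\ge2$ and*
$$d+1+\frac1{d-1}\le\operatorname{GKdim}A\le d^2+1.$$
3. *If $\sigma$ is geometric, then $\operatorname{GKdim}A\notin\big((d-1)^2+2,\ d^2+1\big)$.*
4. *$\operatorname{GKdim}Q\le p+d+1$. Equality holds if $\sigma$ has infinite order and $k$ is uncountable.*

This answers both questions of Rogalski and Zhang for all function fields over $k$. Part (3) is the Second Gap Principle in every dimension. Part (2) rests on the next two theorems.

**Theorem B.** *If $\lambda=1$, then*
$$n^d\prod_{j=0}^{d-2}\max\Big(1,\frac{\delta(n)}{n^{2j}}\Big)\ \lesssim\ v(n)\ \lesssim\ n^d\prod_{j=1}^{d-1}\min\big(\delta(n),n^{2j}\big).$$
*In particular $v(n)\lesssim n^{d^2}$.*

The exponent $d^2$ improves Hu's for every $d\ge3$. It is optimal, being attained by a unipotent Jordan block acting on the $d$-th power of an elliptic curve [LOZ]. The left inequality extends the Hu–Jiang lower bound to birational maps.

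**Theorem C.** *If $d\geq2$ and $\delta$ is unbounded, then $\frac1n\sum_{i=0}^{n-1}L_i\cdot L^{d-1}\gtrsim n^{1/(d-1)}$.*

For $d=2$ and $\lambda=1$, Theorem B gives $v(n)\asymp n^2\delta(n)$. With the Diller–Favre classification, Theorem A(1) then recovers Rogalski's theorem, together with the exact order of the Hilbert function. For non-geometric $\sigma$ and $d\ge3$, I do not prove that $p$ is an integer, and I do not claim that $1/(d-1)$ is optimal.

## 2. Intersection theory

A *class* is a numerical $\mathbb R$-Cartier class on a model, identified with its pullbacks to higher models. Write $\alpha\le\beta$ if $\beta-\alpha$ is pseudoeffective. The automorphism $\sigma$ preserves nefness, this order, and intersection numbers. Intersection numbers of nef classes are monotone in each factor.

A nonzero finite-dimensional subspace $U\subset K$ generates an invertible sheaf on some model, and so defines a nef class $[U]$. We have $[UW]=[U]+[W]$, and $[zU]=[U]$ for $z\in K^*$. If $U\subset W$, then $[U]\le[W]$.

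We use three standard facts, valid in all characteristics (see [Laz, §1.6 and Theorem 2.2.15], [Da] and [Hu, §2]).

* **Siu's inequality.** If $\alpha$ is nef and $\beta$ is nef and big, then $\alpha\le d\,\dfrac{\alpha\cdot\beta^{d-1}}{\beta^d}\,\beta$.
* **Hodge index theorem.** For nef $\alpha_3,\dots,\alpha_d$, the form $(x,y)\mapsto x\cdot y\cdot\alpha_3\cdots\alpha_d$ has at most one positive eigenvalue.
* **Degree bound.** If $1\in U$ and $U$ generates $K$, then $\dim U\le[U]^d+d$. This is the inequality $\deg\ge\operatorname{codim}+1$ for nondegenerate projective varieties.

Any two nef and big classes are comparable. So we may replace $L$ by any nef and big class without changing $\lambda$, or the orders of growth of $v$ and $\delta$. Also $L_{i+1}\asymp L_i$, uniformly in $i$.

By Siu's inequality, $L_{-i}\cdot L^{d-1}=L\cdot L_i^{d-1}\lesssim(L_i\cdot L^{d-1})^{d-1}$. Hence the condition $\lambda=1$ passes to all positive and negative powers of $\sigma$.

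## 3. A Cayley–Hamilton inequality

The next lemma derives a recursion from Siu's inequality, in the spirit of Xie [Xi]. The point is that its constant is universal.

**Lemma 3.1.** *There is a constant $C_d$, depending only on $d$, with the following property. If $\tau\in\operatorname{Aut}_kK$ has dynamical degree $1$, $\varphi\in K$, and $P_i=[k+k\tau^i\varphi]$, then*
$$P_d\le C_d(P_0+\dots+P_{d-1}).$$

*Proof.* We may assume $\varphi\notin k$. Let $r$ be least such that $\varphi,\tau\varphi,\dots,\tau^r\varphi$ are algebraically dependent. Then $1\le r\le d$, and these functions map a model onto a hypersurface $Z\subset(\mathbb P^1)^{r+1}$. Let $h_0,\dots,h_r$ be the coordinate classes on $Z$, and put $a_i=\prod_{l\ne i}h_l\ge0$. We have $a_r>0$.

Suppose $a_j>0$, and put $\beta=\sum_{i\ne j}(a_i+\epsilon)h_i$ with $\epsilon>0$. Since $h_i^2=0$,
$$\beta^r=r!\,a_j\prod_{i\ne j}(a_i+\epsilon),\qquad h_j\cdot\beta^{r-1}\le r!\prod_{i\ne j}(a_i+\epsilon).$$
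Apply Siu's inequality on the normalization of $Z$, let $\epsilon\to0$, and pull back. This gives
$$a_jP_j\le r\sum_{i\ne j}a_iP_i.\tag{3.1}$$
The inequality is trivial when $a_j=0$.

Put $u(m)=P_m\cdot P_0\cdots P_{r-2}\cdot L^{d-r}$ for $m\ge0$. This sequence is nonnegative and subexponential. It vanishes for $m\le r-2$, and $u(r-1)>0$ by algebraic independence. So for any $\rho>1$, the sequence $u(m)\rho^{-m}$ attains a positive maximum at some $m_0\ge r-1$.

For $j<r$, apply $\tau^{m_0-j}$ to (3.1) and intersect with $P_0\cdots P_{r-2}L^{d-r}$. Maximality gives
$$a_j\rho^j\le r^2\max_{i\ne j}a_i\rho^i\qquad(j<r,\ \rho>1).\tag{3.2}$$

For each pair $i\ne j$ with $a_ia_j>0$, the condition $a_i\rho^i/(a_j\rho^j)\in[r^{-2},r^2]$ confines $\log\rho$ to an interval of length at most $4\log r$. Hence some $\rho\in(1,R]$ avoids all these conditions, where $R$ depends only on $d$.

For this $\rho$, the largest term $a_j\rho^j$ exceeds $r^2$ times every other term. By (3.2), its index is $r$. Thus $a_i\le R^da_r/r^2$ for $i<r$, and (3.1) gives $P_r\le R^d\sum_{i<r}P_i$. Now apply $\tau^{d-r}$. ∎

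Put $M_n=\frac1n(L_0+\dots+L_{n-1})$, so that $v(n)=n^dM_n^d$.

**Proposition 3.2.** *If $\lambda=1$, then $L_i\lesssim M_n$ for $|i|\le2n$. Consequently $\sigma^iM_n\asymp M_n$ for $|i|\le n$, and*
$$v(2n)\lesssim v(n),\qquad \delta(2n)\asymp\delta(n)\asymp M_n\cdot L^{d-1}.$$

*Proof.* We may take $L=\sum_j[k+kx_j]$, where the $x_j$ generate $K$, and we may assume $n$ is large. Lemma 3.1 with $\tau=\sigma^m$ gives
$$L_i\le C_d\sum_{l=1}^dL_{i-lm}\qquad(i\in\mathbb Z,\ m\ne0).\tag{3.3}$$

Let $b=\lfloor(n-1)/(2d)\rfloor\ge n/(4d)$. For $0\le i<n$, sum (3.3) over $m=1,\dots,b$ or over $m=-1,\dots,-b$, choosing the sign that keeps all indices in $[0,n)$. This gives $bL_i\le dC_d\,nM_n$, so $L_i\lesssim M_n$ on $[0,n)$.

Using (3.3) with $m=\pm b$ extends the range by $b$ on each side, at the cost of a factor $dC_d$. At most $8d$ extensions cover $[-2n,2n]$. The consequences follow by averaging and monotonicity. ∎

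## 4. Proof of Theorem B and of the Second Gap Principle

Assume $\lambda=1$. Write $M=M_n$, and put
$$e_j=L^j\cdot M^{d-j},\qquad r_j=e_j/e_{j+1}.$$
By Proposition 3.2, $e_{j+1}\lesssim e_j$ and
$$L_i^a\cdot L_{i+1}^b\cdot M^{d-a-b}\asymp e_{a+b}\qquad(0\le i<n).\tag{4.1}$$
Averaging the case $(a,b)=(1,0)$ over $i$ gives $e_0\asymp e_1$. The Hodge index theorem gives $e_j^2\ge e_{j-1}e_{j+1}$. Therefore
$$1\asymp r_0\le r_1\le\dots\le r_{d-1}\asymp\delta(n),\qquad v(n)\asymp n^d\,r_1\cdots r_{d-1}.\tag{4.2}$$

The following estimate uses the Hodge index theorem in a way related to [Hu]. Here an iterate is compared with the average $M$, rather than with another iterate.

**Lemma 4.1.** *For $1\le j\le d-1$, we have $r_j\lesssim n^2r_{j-1}$.*

*Proof.* Put $\gamma=\sqrt{e_{j-1}e_{j+1}}/e_j=\sqrt{r_{j-1}/r_j}$, and define linear forms
$$\ell_i(x)=\frac{x\cdot L_i^j\cdot M^{d-j-1}}{L_i^j\cdot M^{d-j}}.$$
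We claim that $|\ell_i(L_s)-\ell_{i+1}(L_s)|\lesssim\gamma$ for $0\le i,s<n$.

Fix $a,b\geq0$ with $a+b=j-1$, and let $q(x,y)=x\cdot y\cdot L_i^aL_{i+1}^bM^{d-j-1}$. The classes
$$x=L_s-\frac{q(L_s,M)}{q(M,M)}M,\qquad y=\frac{L_i}{q(L_i,M)}-\frac{L_{i+1}}{q(L_{i+1},M)}$$
lie in $M^\perp$, on which $q$ is negative semidefinite. By (4.1) and $L_s\lesssim M$,
$$-q(x,x)\le\frac{q(L_s,M)^2}{q(M,M)}\lesssim e_{j-1},\qquad -q(y,y)\le\frac{2q(L_i,L_{i+1})}{q(L_i,M)\,q(L_{i+1},M)}\lesssim\frac{e_{j+1}}{e_j^2}.$$
Cauchy–Schwarz gives $|q(L_s,y)|=|q(x,y)|\lesssim\gamma$. Summed over $a=0,\dots,j-1$, the numbers $q(L_s,y)$ telescope to $\ell_i(L_s)-\ell_{i+1}(L_s)$. This proves the claim.

Also $\ell_s(L_s)\asymp e_{j+1}/e_j\lesssim\gamma$. Hence $\ell_0(L_s)\lesssim n\gamma$ for $0\le s<n$. Averaging over $s$ gives $1=\ell_0(M)\lesssim n\gamma$. ∎

**Proof of Theorem B.** Lemma 4.1 and (4.2) give
$$r_j\lesssim\min(\delta(n),n^{2j}),\qquad r_{d-1-j}\gtrsim\max(1,\delta(n)n^{-2j}).$$
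Multiply these bounds and use (4.2). ∎

**Proposition 4.2.** *If $\sigma$ is geometric and $\lambda=1$, then $p=d^2$ or $p\le(d-1)^2+1$.*

*Proof.* Assume $d\ge2$, and take $L$ ample on a model $X$ on which $f$ is an automorphism. The action on the lattice $N^1(X)$ has spectral radius $\lambda=1$, so its eigenvalues are roots of unity.

Passing to a power of $\sigma$ does not change $p$, by Proposition 3.2 and $L_{i+1}\asymp L_i$. So we may assume the action is unipotent. Then $L_{i_1}\cdots L_{i_d}$ is a symmetric polynomial in $(i_1,\dots,i_d)$. It is positive on $\mathbb Z^d$ and invariant under simultaneous translation of the variables.

Let $\Psi$ be its top homogeneous part, of degree $m$. Then $\Psi$ is symmetric, translation invariant, and nonnegative on $\mathbb R^d$. Riemann sums give
$$\frac{e_0}{n^m}\to\int_{[0,1]^d}\Psi>0,\qquad \frac{e_2}{n^m}\to I:=\int_{[0,1]^{d-2}}\Psi(0,0,x_3,\dots,x_d).$$
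In particular $p=d+m$.

If $I=0$, then $\Psi$ vanishes on the hyperplane $x_1=x_2$. Being nonnegative and symmetric, it is divisible by $\prod_{i<j}(x_i-x_j)^2$. So $m\ge d(d-1)$, and $p=d^2$ by Theorem B.

If $I>0$, then $r_1\asymp1$. Lemma 4.1 gives $r_j\lesssim n^{2(j-1)}$ for $j\geq1$. By (4.2), $p\le d+(d-1)(d-2)=(d-1)^2+1$. ∎

## 5. Hilbert functions

Let $V$ be a subspace with basis $1,x_1,\dots,x_N$ that generates $K$, and take $L=[V]$. Put
$$W_n=V\,\sigma(V)\cdots\sigma^{n-1}(V),\qquad h(n)=\dim W_n,\qquad X^\circ=\operatorname{Spec}k[x_1,\dots,x_N].$$
The degree bound gives $h(n)\le v(n)+d$. For the reverse inequality we use the classical Bézoutian determinant; compare the interpolation estimates of [CP].

**Lemma 5.1.** *There are an integer $c\geq1$, independent of $n$, and dense smooth open sets $X_n\subset X^\circ$ with the following property. Let $w_1,\dots,w_d\in W_n$, and let $Z\subset X_n$ be a finite set of transversal common zeros. Then for each $z\in Z$, some $b_z\in W_n^c$ is nonzero at $z$ and vanishes on $Z\setminus\{z\}$.*

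*Proof.* The functions $\sigma^ix_j$, for $0\le i<n$, embed a dense open subset of $X^\circ$ in $(\mathbb A^N)^n$. Call the coordinate blocks $y^{(0)},\dots,y^{(n-1)}$. A polynomial of degree at most $c$ in each block restricts to an element of $W_n^c$.

Write $\sigma x_j=p_j(x)/q_j(x)$. Choose $N-d$ polynomials $g_l$ vanishing on $X^\circ$ whose differentials are independent at its generic point. The $Nn-d$ polynomials
$$g_l(y^{(0)}),\qquad q_j(y^{(i)})\,y_j^{(i+1)}-p_j(y^{(i)})\quad(0\le i\le n-2)$$
vanish on the image. Their Jacobian is block triangular, so it has full rank on a dense smooth open set $X_n$.

Adjoin lifts of $w_1,\dots,w_d$ of degree at most one in each block. We obtain $Nn$ polynomials $F_a$ in $Nn$ variables, with invertible Jacobian at each point of $Z$. Each block occurs in boundedly many $F_a$. So the sum of their degrees in any one block is at most a constant $c$ independent of $n$.

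Expanding at $z$, write $F_a(y)=\sum_lB_{al}(y)(y_l-z_l)$, where the block degrees of $B_{al}$ are at most those of $F_a$. Then $b_z=\det(B_{al})$ restricts to an element of $W_n^c$. Its value at $z$ is the Jacobian determinant, which is nonzero. At any other common zero $z'$, the matrix kills $z'-z$, so $b_z(z')=0$. ∎

By Bertini's theorem, $d$ general elements of $W_n$ have $v(n)$ transversal common zeros in $X_n$. Hence
$$\dim W_n^c\ge v(n).\tag{5.1}$$
To remove the exponent $c$, we use the linear Plünnecke inequality [Le]. We include Petridis's argument [Pe].

**Lemma 5.2.** *If $U,W\subset K$ are nonzero finite-dimensional subspaces and $\dim UW\le\alpha\dim U$, then $\dim W^c\le\alpha^c\dim U$.*

*Proof.* Choose $0\ne U'\subset U$ minimizing $\beta=\dim U'W/\dim U'$, so that $\beta\le\alpha$. We show by induction on $\dim T$ that $\dim U'WT\le\beta\dim U'T$ for every finite-dimensional $T\subset K$.

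Write $T=T'\oplus kx$ and $U''=\{u\in U':ux\in U'T'\}$. Since $U''Wx\subset U'WT'$,
$$\dim U'WT\le\dim U'WT'+\dim U'W-\dim U''W\le\beta(\dim U'T'+\dim U'-\dim U'').$$
The right side equals $\beta\dim U'T$. Now take $T=k,W,\dots,W^{c-1}$ in turn. ∎

**Proposition 5.3.** *If $\lambda=1$, then $h(n)\asymp v(n)$.*

*Proof.* Apply Lemma 5.2 to $U=W_n$ and $W=\sigma^nW_n$, whose product is $W_{2n}$. With (5.1), this gives
$$v(n)\le\big(h(2n)/h(n)\big)^c\,h(n).$$
Put $\rho(n)=v(n)/h(n)$. Since $v(2n)\le Cv(n)$, we obtain $\rho(2n)\le C\rho(n)^{1-1/c}$. By induction, $\rho(2^j)\le\max(\rho(1),C^c)$. Monotonicity of $h$ and $v$, together with $v(2n)\le Cv(n)$, then bounds $\rho(n)$ for all $n$. ∎

**Proof of Theorem A(1) and A(3).** Since $A$ is big, it contains $Vs$, where $s=ut^m$ for some $m\geq1$, and $V\ni1$ generates $K$. Proposition 5.3 for $\sigma^m$ gives
$$\dim A_{mn}\ge\dim(Vs)^n\gtrsim(L_0+L_m+\dots+L_{m(n-1)})^d\asymp v(mn).$$
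The set of $n$ with $A_n\ne0$ is a finite union of progressions $b+m\mathbb N$. Multiplying by a nonzero element of each $A_b$ gives $\dim A_n\gtrsim v(n)$ on this set.

If $A$ is finitely generated, then $A\subset k\langle V't\rangle$ for some finite-dimensional $V'\ni1$ generating $K$. So $\dim A_n\lesssim v(n)$ by the degree bound. It follows that $\sum_{i\le n}\dim A_i\asymp n\,v(n)$, and $\operatorname{GKdim}A=p+1$.

A general big $A$ is a directed union of finitely generated big subalgebras, so it has the same GK-dimension. Part (3) now follows from Proposition 4.2. ∎

**Proof of Theorem A for $\lambda>1$.** Take $V$ and $s=ut^m$ as above. Replacing $s$ by a power, assume $\lambda^m>2$, and put $\tau=\sigma^m$.

The sum of the classes $[k+k\varphi]$ over a basis of $V$ is big. So for some $\varphi\in V$, the numbers $c_i=[k+k\tau^i\varphi]\cdot L^{d-1}$ satisfy $\limsup c_i^{1/i}=\lambda^m>2$.

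Suppose that $s$ and $\varphi s$ do not generate a free algebra. Then the products $\prod_{i\in I}\tau^i\varphi$, for $I\subset\{0,\dots,j\}$, are linearly dependent for some least $j$. Thus $\tau^j\varphi$ is a ratio of two elements of $\prod_{i<j}(k+k\tau^i\varphi)$, and
$$[k+k\tau^j\varphi]\le\sum_{i<j}[k+k\tau^i\varphi].$$
Applying $\tau^l$ gives $c_{l+j}\le c_l+\dots+c_{l+j-1}$ for all $l$. Hence $c_l\lesssim2^l$, a contradiction. ∎

## 6. Proof of Theorem A(4)

**Upper bound.** Every finitely generated subalgebra of $Q$ lies in one generated by $U=V+kt+kt^{-1}$, with $V$ as in §5. We have
$$U^n\subset\bigoplus_{|i|\le n}(\sigma^{-n}W_{2n+1})^n\,t^i.$$
The degree bound and Proposition 3.2 give $\dim U^n\lesssim n^{d+1}v(n)$.

**Lower bound.** Let $\sigma$ have infinite order and let $k$ be uncountable. Shrink $X_n$ so that $f^0,\dots,f^{n-1}$ are open immersions $X_n\to X^\circ$ taking pairwise distinct values at every point.

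Choose $s_1,\dots,s_d\in V$ very general. For $\mathbf i=(i_1,\dots,i_d)\in\{0,\dots,n-1\}^d$, let $Z_{\mathbf i}\subset X_n$ be the set of common zeros of $\sigma^{i_1}s_1,\dots,\sigma^{i_d}s_d$. For all $n$ and $\mathbf i$, the following hold.

* The set $Z_{\mathbf i}$ consists of $L_{i_1}\cdots L_{i_d}$ transversal zeros, by Bertini's theorem.
* If $0\le i<n$ and $i\ne i_j$, then $\sigma^is_j$ has no zero on $Z_{\mathbf i}$. Indeed, such a zero imposes $d+1$ independent linear conditions on $(s_1,\dots,s_d)$, whereas $\dim X_n=d$.

Take $b_{\mathbf i,z}\in W_n^c$ from Lemma 5.1 applied to $Z_{\mathbf i}$. We claim that the $n^dv(n)$ functions
$$b_{\mathbf i,z}\prod_{j=1}^d(\sigma^{i_j}s_j)^{-a_j}\qquad(z\in Z_{\mathbf i},\ 1\le a_j\le n)$$
are linearly independent.

Given a nontrivial relation, choose a term $(\mathbf i,z,\mathbf a)$ occurring in it, with $\sum a_j$ maximal. Expand the relation at $z$ in the local coordinates $u_j=\sigma^{i_j}s_j$, and take the coefficient of $\prod u_j^{-a_j}$.

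A term with $\mathbf i'\ne\mathbf i$ has no pole in some $u_j$, so it contributes zero. A term with the same $\mathbf i$ and $\mathbf a'\ne\mathbf a$ contributes zero by maximality. A term $(\mathbf i,z',\mathbf a)$ contributes its coefficient times $b_{\mathbf i,z'}(z)$. So only the chosen term contributes, and its contribution is nonzero. This contradiction proves the claim.

Multiply these functions by $1,t,\dots,t^{n-1}$. We obtain $n^{d+1}v(n)$ independent elements of $(U+\sum_jks_j^{-1})^{Cn}$, with $C$ independent of $n$. Hence $\operatorname{GKdim}Q\ge p+d+1$. ∎

## 7. Proof of Theorem C and Theorem A(2)

The proof combines the action on hypersurfaces studied by Cantat and Cornulier [CC] with a relative form of Urech's dimension count [Ur]. Besides de Jong's alterations [dJ], we use two known results, valid in all characteristics.

* **Regularization** (Weil; see [Ya]). An automorphism of a function field with bounded degrees is induced by an automorphism of a projective model.
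* **Picard theory** ([La, Chapter VI], [LN]). On a normal projective variety $X$, the group $N(X)$ of Weil divisors modulo algebraic equivalence is finitely generated. The algebraically trivial divisor classes are exactly the pullbacks of $\operatorname{Pic}^0(\mathrm{Alb})$, where $X\dashrightarrow\mathrm{Alb}$ is the Albanese map, universal for rational maps to abelian varieties. In particular, these classes form a divisible group.

Theorem C is clear if $\lambda>1$. By Proposition 3.2, it remains to assume
$$\lambda=1,\qquad\liminf_{n\to\infty}\ \delta(n)^{d-1}/n=0,\tag{7.1}$$
and to prove that $\delta$ is bounded. Both the hypothesis and the conclusion are unchanged on passing to a power of $\sigma$. Write $\delta_i=\delta(|i|)$.

Since $d\ge2$, we have $\liminf\delta(n)/n=0$. By Jordan form, an unbounded orbit of a linear automorphism reaches norm $\gtrsim n$ within the times $|i|\le n$. This gives the following principle.

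> **(∗)** Under an automorphism of a finitely generated abelian group, an orbit whose $i$-th term has norm $O(\delta_i)$ after tensoring with $\mathbb R$ is finite.

On a model $X$ with a fixed ample class, let $\|G\|$ be the sum of the degrees of the positive and negative parts of a Weil divisor $G$. Let $\operatorname{pol}(U)$ be the least Weil divisor with $\operatorname{div}\varphi+\operatorname{pol}(U)\ge0$ for all nonzero $\varphi\in U$. It is the pushforward to $X$ of the divisor defining $[U]$. So, for fixed $U\ni1$ and fixed $\varphi\ne0$,
$$\|\operatorname{pol}(\sigma^iU)\|\lesssim\delta_i,\qquad\|\operatorname{div}\sigma^i\varphi\|\lesssim\delta_i.\tag{7.2}$$

### Step 1. An invariant set of prime divisors

Choose a model $X$ with a separable generically finite morphism $\psi:X\to\mathbb P^d$. Regard its set $\mathcal H$ of prime divisors as a set of valuations of $K$.

Every divisor contracted by $f^i$ lies in the ramification divisor of $\psi f^i$. That divisor has class $K_X+(d+1)(\psi f^i)^*\mathcal O(1)$, and hence degree $O(\delta_i)$. The same holds for $f^{-i}$. Therefore $|\mathcal H\,\triangle\,\sigma^i\mathcal H|\lesssim\delta_i$.

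The case $i=1$ shows that only finitely many $\sigma$-orbits meet $\mathcal H$ without being contained in it. It also shows that, on each infinite orbit, the indicator function of $\mathcal H$ is eventually constant in both directions. The two constants agree, since otherwise $|\mathcal H\triangle\sigma^n\mathcal H|\ge n$ for all $n$.

Hence $\mathcal H$ differs by a finite set from a $\sigma$-stable set $S$ of divisorial valuations. On every sufficiently high model, $S$ is a cofinite subset of the prime divisors.

### Step 2. The bounded subfield

Put $\operatorname{ht}\varphi=[k+k\varphi]\cdot L^{d-1}$. This function is subadditive under sums and products, and invariant under inversion. So
$$F=\{\varphi\in K:\ \sup\nolimits_{i\in\mathbb Z}\operatorname{ht}(\sigma^i\varphi)<\infty\}$$
is a $\sigma$-stable subfield. On $F$, the height is comparable to the analogous height defined on a model of $F$. One inequality follows from Siu's inequality on that model, and the other from the projection formula.

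We show that $F$ contains the function field of the Albanese image. Take $X$ such that $a:X\to\mathrm{Alb}$ is a morphism. By universality, $f$ induces an automorphism of the variety $\mathrm{Alb}$.

Finitely many general complete intersection curves in $X$ generate $\mathrm{Alb}$. Pulling back to their Jacobians shows that $a^*\alpha\cdot L^{d-1}>0$ for every nonzero nef real class $\alpha$ on $\mathrm{Alb}$. So the orbit of an ample class on $\mathrm{Alb}$ has norm $O(\delta_i)$, and it is finite by (∗). This proves the assertion.

Apply regularization to $F$, and then normalize the graph of the equivariant map to $\mathrm{Alb}$. We obtain a model $Y$ of $F$ on which $\sigma$ is an automorphism, with a morphism $Y\to\mathrm{Alb}$. Ample classes on $Y$ have bounded, hence finite, orbits. After passing to a power, $\sigma$ acts trivially on $N^1(Y)$.

Now fix a sufficiently high model $X$ with a morphism $\pi:X\to Y$. Let $B$ be the sum of the prime divisors of $X$ outside $S$. Let $\mathcal G$ be the group of numerically trivial Cartier divisors on $Y$. By Picard theory, every algebraically trivial divisor on $X$ has the form $\operatorname{div}u+\pi^*G$ with $u\in K^*$ and $G\in\mathcal G$.

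**Claim.** *If $Z=\operatorname{div}u+\pi^*G$ is supported on $B$, where $G\in\mathcal G$, then $Z\in\pi^*\mathcal G$.*

Such divisors form a lattice. They are Cartier, so they can be evaluated at all divisorial valuations. Since $S$ is stable, $\sigma$ acts on the lattice by $Z\mapsto\operatorname{div}\sigma u+\pi^*\sigma G$.

Writing $G$ as a difference of effective Cartier divisors shows that $\|\pi^*\sigma^iG\|$ is bounded. By (7.2) and (∗), the orbit of $Z$ is finite. Hence $\|\operatorname{div}\sigma^iu\|$ is bounded, so $u\in F$. This proves the claim.

### Step 3. Twisting $\sigma$

Let $V\ni1$ generate $K$, and put $H_i=\operatorname{pol}(\sigma^iV)$.

The class of $H_i$ in $N(X)_{\mathbb R}$ has norm $O(\delta_i)$. To see this, take a smooth projective alteration $X'\to X$. The polar divisor of $\sigma^iV$ on $X'$ is effective of degree $O(\delta_i)$, so its Néron–Severi class has norm $O(\delta_i)$. Its pushforward is a fixed positive multiple of $H_i$.

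The automorphism $\sigma$ acts on $\mathbb Z^{(S)}/\operatorname{div}(K^*)|_S$. The quotient of this group by its largest divisible subgroup is $N(X)$ modulo the components of $B$. In this quotient, $\sigma^i$ sends the class of $H_0$ to that of $H_i$. By (∗), after passing to a power, this class is fixed. So
$$(H_1-H_0)|_S=(\operatorname{div}g+\pi^*G)|_S$$
for some $g\in K^*$ and $G\in\mathcal G$.

Define the $\sigma$-semilinear bijection $\theta(\varphi)=g\,\sigma(\varphi)$ of $K$, and write $\theta^i=g_i\sigma^i$ for $i\in\mathbb Z$. Iterating the last identity gives
$$H_i-\operatorname{div}g_i=H_0+\pi^*G_i+Z_i,\tag{7.3}$$
with $G_i\in\mathcal G$ and $Z_i$ supported on $B$.

In this iteration we may take $G$, and hence each $G_i$, algebraically trivial. Then the class of $Z_i$ in $N(X)_{\mathbb R}$ is $O(\delta_i)$. So $Z_i$ lies within $O(\delta_i)$ of an algebraically trivial divisor supported on $B$. By the Claim, we can absorb that divisor into $\pi^*G_i$. Thus (7.3) holds with $\|Z_i\|\lesssim\delta_i$.

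### Step 4. A finite-dimensional stable space

Put $T_n=\sum_{|i|\le n}\theta^iV$. The left side of (7.3) is $\operatorname{pol}(\theta^iV)$. We claim that
$$\dim_F(FT_n)\lesssim\delta(n)^{d-1}.\tag{7.4}$$

If $F\ne k$, the generic fibre of $\pi$ has dimension at most $d-1$. On it, $FT_n$ consists of sections of $H_0+\lceil C\delta(n)\rceil B$. This gives (7.4).

If $F=k$, then $G_i=0$, so $[T_n]\cdot L^{d-1}\lesssim\delta(n)$. Put $\beta=[T_n]$, and choose $|j|\le n$ with $L_j\cdot L^{d-1}=\delta(n)$. Intersecting Siu's inequality
$$L_j\le d\,\frac{L_j\cdot\beta^{d-1}}{\beta^d}\,\beta$$
with $L^{d-1}$ gives $\beta^d\lesssim L_j\cdot\beta^{d-1}$.

Siu's inequality also gives $\sigma^{-j}\beta\le[T_{2n}]\lesssim\delta(n)L$, so $\beta\lesssim\delta(n)L_j$. Hence $\beta^d\lesssim\delta(n)^{d-1}$, and the degree bound gives (7.4).

By (7.1) and (7.4), the chain $F(V+\theta V+\dots+\theta^mV)$ cannot increase strictly for all $m$. So $V$ lies in a finite-dimensional $F$-subspace $E\subset K$ with $\theta E=E$.

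If $F=k$, then $[\sigma^iV]\le[E]$ for all $i$, and $\delta$ is bounded. Assume from now on that $\dim Y\ge1$.

### Step 5. The height of the cocycle

Let $\mathbf e=(\varepsilon_1,\dots,\varepsilon_r)^{\mathsf T}$ be an $F$-basis of $E$. For $i\ge0$, write $\theta^i\mathbf e=R_i\mathbf e$. With $R=R_1$, we have
$$R_i=\sigma^{i-1}(R)\cdots\sigma(R)\,R\in\mathrm{GL}_r(F).$$
For a prime divisor $y$ of $Y$, put $\nu_y=-\operatorname{ord}_y$, and extend $\nu_y$ to matrices by taking the maximum over the entries. The projective height of $R_i$ is
$$\eta(i)=\sum_y\nu_y(R_i)\deg y\ \ge0.$$
Degrees on $Y$ are taken with respect to an ample class, and are $\sigma$-invariant.

**(a) We have $\eta(i)\lesssim\delta_i$.**

Choose an effective divisor $D$ on $X$ bounding the poles of the $\varepsilon_j$. The sheaf $E\cap\pi_*\mathcal O_X(D)$ is coherent, and it contains $\bigoplus\mathcal O_Y\varepsilon_j$ with torsion quotient. So there are constants $c_y\ge0$, almost all zero, with the following property. If $\sum a_j\varepsilon_j\in E$ has no pole along the prime divisors of $X$ mapping onto $y$, then $\nu_y(a_j)\le c_y$ for all $j$.

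By (7.2) and (7.3), the divisors $\Theta_{ij}=\operatorname{div}(\theta^i\varepsilon_j)+\pi^*G_i$ satisfy $\|\Theta_{ij}\|\lesssim\delta_i$. Let $m_i(y)$ be the largest absolute value of a coefficient of some $\Theta_{ij}$ along a prime divisor mapping onto $y$. Multiplying $\theta^i\varepsilon_j$ by a power of a uniformizer at $y$ gives
$$\nu_y(R_i)\le\operatorname{ord}_yG_i+m_i(y)+c_y.$$
We have $\deg G_i=0$, and $\deg y\lesssim\deg\Gamma$ whenever a prime divisor $\Gamma$ maps onto $y$. Summing with weights $\deg y$ proves (a).

**(b) After passing to a power, $\eta(i)=\mu i+O(1)$ for some $\mu$.**

Call $y$ *bad* if $R\notin\mathrm{GL}_r(\mathcal O_{Y,y})$. Only the finitely many orbits containing a bad divisor contribute to $\eta$. After passing to a power, each such orbit is infinite or a single fixed divisor.

*Infinite orbits.* Write the orbit as $y_j=\sigma^jy_0$, with its bad members in the range $|j|\le J$. The factor $\sigma^l(R)$ is invertible at $y_j$ unless $|j-l|\le J$. So for $J\le j\le i-1-J$,
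$$\nu_{y_j}(R_i)=\nu_{y_0}\big(\sigma^J(R)\cdots\sigma^{-J}(R)\big),$$
which is independent of $i$ and $j$. For $j<-J$ or $j>i-1+J$, the value is zero. The remaining terms are bounded in number and size. The orbit therefore contributes a linear function of $i$, up to $O(1)$.

*Fixed divisors.* Here $\nu_y(R_i)$ is the logarithmic operator norm of $\theta^i$. Up to $O(1)$, it is the maximum of the logarithmic operator norms on the cyclic subspaces generated by the $\varepsilon_j$, each computed in any weighted coordinate norm.

Consider a cyclic subspace with basis $w,\theta w,\dots,\theta^{s-1}w$ and relation $\theta^sw=\sum_{l<s}b_l\theta^lw$. Put
$$\mu_0=\max_l\frac{\nu_y(b_l)}{s-l},\qquad \nu\Big(\sum_{l<s}a_l\theta^lw\Big)=\max_l\big(\nu_y(a_l)+l\mu_0\big).$$
Then $\theta$ raises $\nu$ by at most $\mu_0$, and $\nu(\theta^sw)=s\mu_0$.

The associated graded space has rank $s$ over the graded field of $(F,\nu_y)$. The semilinear operator of degree $\mu_0$ induced on it by $\theta$ has nonzero $s$-th power, so it is not nilpotent. Hence $\theta^i$ has logarithmic norm exactly $i\mu_0$ on this subspace. This proves (b).

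### Conclusion

Since $\liminf\delta(n)/n=0$, statements (a) and (b) force $\mu=0$. So $\eta$ is bounded, and ratios of entries of $R_i$ have bounded height.

It follows that $\sigma^i(\varepsilon_j/\varepsilon_1)=(R_i\mathbf e)_j/(R_i\mathbf e)_1$ has bounded height for $i\ge0$. Since $1\in V\subset E$, the elements $\varepsilon_j/\varepsilon_1$ generate $K$ over $F$. Hence $L_i\cdot L^{d-1}$ is bounded for $i\geq0$, and $\delta$ is bounded by Proposition 3.2. This proves Theorem C. ∎

**Proof of Theorem A(2).** If $\delta$ is bounded, as it always is for $d=1$, then Theorem B gives $p=d$. Otherwise Theorems B and C give
$$n^{d+1/(d-1)}\lesssim n^d\delta(n)\lesssim v(n)\lesssim n^{d^2}.$$
Now apply Theorem A(1). ∎
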